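\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\SW}{\mathbf{A}_W}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\lgmod}{\textup{-}\mathrm{gmod}}
\newcommand{\lgmodfd}{\textup{-}\mathrm{gmod}_{\mathrm{fd}}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\bnabla}{{\bar\nabla}}
\newcommand{\bDelta}{{\bar\Delta}}
\newcommand{\tK}{{\tilde K}}
\newcommand{\Ex}{\mathcal{E}x_W}
\newcommand{\phy}{\mathbf{f}}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\Dfd}{\Db_{\mathrm{fd}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\uHom}{\underline{\Hom}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\simto}{\overset{\sim}{\to}}
\DeclareMathOperator{\gr}{gr}
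\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rad}{rad}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Kostka systems for all complex reflection groups]{Kostka systems and exotic $t$-structures\\ for all complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Achar attached an exotic $t$-structure and a derived equivalence to each Kostka system coming from a generalized Springer correspondence. We construct Kostka systems, and prove the derived equivalence, for every complex reflection group, with characters ordered by the $c$-function of a rational Cherednik algebra at any real parameter. We do the same for every finite Coxeter group with characters ordered by two-sided cells. The main tool is a Bochner-type vanishing theorem for Koszul homology.
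\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $W$ be a complex reflection group acting on $\fh$, and let $\SW$ be the skew group ring of $W$ with the symmetric algebra of $\fh$. Given a total preorder $\precsim$ on $\Irr(W)$, Kato~\cite{kat:hsgp} defined finite-dimensional graded $\SW$-modules $\bnabla_\chi$. In favorable cases they form a \emph{Kostka system}, and their graded characters are then the Green functions computed by the Lusztig--Shoji algorithm. Using perverse sheaves on the nilpotent cone, he showed that this happens when $\precsim$ comes from a generalized Springer correspondence~\cite{kat:hsgp, kat:asea}. For those preorders, Achar~\cite{ach} used the $\bnabla_\chi$ to define an \emph{exotic} $t$-structure on the derived category $\Dfd(\SW)$ of finite-dimensional modules. His main theorem is that its heart $\Ex$ satisfies
\begin{equation}\label{eqn:main}
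\Db\Ex \simto \Dfd(\SW).
\end{equation}
He pointed out that an extension to other reflection groups would need a proof of Kato's results that avoids the nilpotent cone.

In this paper we give such a proof for a large class of preorders. Our main result (Theorem~\ref{thm:dereq}) is that the Kostka system, the exotic $t$-structure and the equivalence~\eqref{eqn:main} exist in the following situations.
\begin{enumerate}
\item $W$ is \emph{any} complex reflection group, $c$ is any real parameter for its rational Cherednik algebra, and characters are ordered by the scalar by which $\sum_s c(s)s$ acts (the sum is over reflections). Ties between different Calogero--Moser families may be broken arbitrarily.
\item $W$ is \emph{any} finite Coxeter group, and Lusztig's families are ordered in any way compatible with the Kazhdan--Lusztig order, for instance by the $a$-function.
\end{enumerate}
The argument is uniform, and does not use the classification of reflection groups. We also extend the exotic $t$-structure and the derived equivalence to all finitely generated modules. In the larger heart the projective $\SW$-modules are tilting objects, as anticipated in~\cite[\S 6.3]{ach}.

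\subsection{Analogy with Hodge theory}

The problem is to control all the syzygies of $\bnabla_\chi$, knowing only its relations. We put a Hermitian metric on $\bnabla_\chi$ for which multiplication by $\fh$ and its adjoint satisfy the defining relation of the Cherednik algebra \emph{as an inequality}. This plays the role of Nakano positivity, and the Bochner--Kodaira method then gives a vanishing theorem (Theorem~\ref{thm:vanish}). In the case of equality we obtain a map between Verma modules. In situation~(2) it remains to show that these maps respect the Kazhdan--Lusztig order (Theorem~\ref{thm:kl}). That statement also yields one inclusion in the Gordon--Martino conjecture~\cite{gom} at equal parameters (Corollary~\ref{cor:cm}); see~\cite{bt} for earlier cases of that conjecture.

\subsection{Green functions for complex reflection groups}

Kato's paper~\cite{kat:hsgp} contains some further Kostka systems in type $BC$. Higuchi~\cite{hig} classified the relevant preorders for dihedral groups of order $2n$ with $n$ odd, following numerical work of Achar--Aubert~\cite{aa}. Polishchuk--Van den Bergh~\cite{pv} obtained related semiorthogonal decompositions for Weyl groups and for $G(m,1,n)$. We know of no earlier construction that applies to all complex reflection groups.

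Geck--Malle~\cite{gm} proposed running the Lusztig--Shoji algorithm on families, and Kato asked in the introduction of~\cite{kat:hsgp} for a theory covering that setting. Situation~(2) provides one for all finite Coxeter groups. In both situations the resulting Kostka functions are polynomials with nonnegative integer coefficients (Corollary~\ref{cor:green}).

Our results have limits. The theory does not extend to every preorder (Remark~\ref{rmk:s3}), and we do not classify the preorders for which it works. The Springer preorders are covered by Theorem~\ref{thm:dereq}, but for them we still rely on Kato's geometric input. We do not address the degree bounds or the point counts for special pieces in~\cite{gm}, nor the $a$-function order for non-real groups.

\section{Notation and preliminaries}

\subsection{$\SW$-modules}

Let $W \subset \mathrm{GL}(\fh)$ be a finite complex reflection group; we allow $\fh^W \ne 0$. Let $S$ be the symmetric algebra of $\fh$, with $\fh$ in grade~$1$, and let $\SW = \C[W] \mathbin{\#} S$. Modules are graded and finitely generated. We write $M_n$ for the grade-$n$ part of $M$, and set
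\[
(M\la 1\ra)_n = M_{n-1}, \qquad \uHom^i(M,N) = \textstyle\bigoplus_n \Hom(M\la n\ra, N[i]).
\]
The bounded derived category of modules is $\Db(\SW)$, and $\Dfd(\SW)$ consists of the objects with finite-dimensional cohomology.

For $\chi \in \Irr(W)$, let $L_\chi$ be the corresponding simple module in grade~$0$, and let $P_\chi = S \otimes L_\chi$ be its projective cover. The \emph{types} of a representation of $W$ are the irreducible characters occurring in it. The functor $\D = R\uHom_S(-,S)$ is an antiautoequivalence of $\Db(\SW)$ with $\D P_\chi \cong P_{\bar\chi}$.

Fix a $W$-invariant Hermitian inner product on $\fh$, an orthonormal basis $\{x_a\}$, and the dual basis $\{y_a\}$ of $\fh^*$. On $\Lambda^\bullet\fh$, let $e_a$ be exterior multiplication by $x_a$, and let $\iota_a$ be its adjoint. The graded $W$-module $\Tor_p(M) = \Tor_p^S(\C,M)$ is the homology of the Koszul complex
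\[
M \otimes \Lambda^\bullet\fh, \qquad d = \textstyle\sum_a x_a \otimes \iota_a,
\]
where $\Lambda^p\fh$ has grade $p$. The minimal projective resolution of $M$ is finite, with terms $S \otimes \Tor_p(M)$.

Filtrations are descending and separated, hence finite in each grade. So each constituent of $\Tor_p$ of a filtered module occurs in $\Tor_p$ of one of its subquotients.

\subsection{Kostka preorders}

Let $\precsim$ be a total preorder on $\Irr(W)$. Its equivalence classes are called \emph{phyla}. The \emph{conjugate} preorder is its image under $\chi \mapsto \bar\chi$. Unlike~\cite{ach}, we do not assume that $\chi \sim \bar\chi$.

Let $\nabla_\chi$ be the quotient of $P_\chi$ by the submodule generated by all copies of $L_\psi\la n\ra$ with $\psi \prec \chi$. Let $\bnabla_\chi$ be the quotient by the submodule generated by those with $\psi \precsim \chi$ and $n > 0$. The latter is killed by the invariants of positive grade, so it is finite-dimensional.

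\begin{defn}\label{defn:kostka}
The preorder is \emph{stratifying} if for every $\chi$:
\begin{enumerate}
\item $\nabla_\chi$ has a filtration by modules $\bnabla_\psi\la n\ra$ with $\psi \sim \chi$;
\item the kernel of $P_\chi \to \nabla_\chi$ has a finite filtration by modules $\nabla_\psi\la n\ra$ with $\psi \prec \chi$.
\end{enumerate}
It is a \emph{Kostka preorder} if both it and its conjugate are stratifying.
\end{defn}

Kato's theorem, which is the input to~\cite{ach}, says that a generalized Springer correspondence gives a Kostka preorder; see~\cite[Theorem~4.4]{ach}.

\begin{lem}\label{lem:basic}
Suppose that $\precsim$ is stratifying.
\begin{enumerate}
\item $\nabla_\chi$ has a finite projective resolution that begins with $P_\chi$ and whose other terms are sums of $P_\psi\la n\ra$ with $\psi \prec \chi$.
\item If all types of $M$ are $\succsim \chi$, then $\uHom^i(\nabla_\chi,M) = 0$ for $i \ne 0$.
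\item All types of $\Tor_\bullet(\bnabla_\chi)$ are $\precsim \chi$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from Definition~\ref{defn:kostka}(2) by induction on phyla, and it implies~(2). The kernel of $\nabla_\chi \to \bnabla_\chi$ is filtered by $\bnabla_\psi\la n\ra$ with $\psi \sim \chi$. So each type of $\Tor_p(\bnabla_\chi)$ occurs in $\Tor_p(\nabla_\chi)$ or in some $\Tor_{p-1}(\bnabla_\psi)$ with $\psi \sim \chi$. Part~(3) follows by induction on $p$.
\end{proof}

\begin{rmk}\label{rmk:s3}
Let $W = \mathfrak{S}_3$, with two-dimensional reflection character $\rho$, and take $\mathrm{triv} \prec \mathrm{sgn} \prec \rho$. Then $\bnabla_\rho = L_\rho$, while $\bnabla_{\mathrm{sgn}}$ has graded pieces $L_{\mathrm{sgn}}, L_\rho, L_\rho$ in grades $0,1,2$. Its top piece contributes $L_\rho\la 4\ra$ to $\Tor_2$, so $\uHom^2(\bnabla_{\mathrm{sgn}},\bnabla_\rho) \ne 0$. Thus this preorder is not stratifying, and its $\bnabla_\chi$ are not a quasi-exceptional set in the sense of~\cite{ach}.
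\end{rmk}

\subsection{Heights}

A \emph{real parameter} is a conjugation-invariant function $c$ on the set of reflections with $c(s^{-1}) = \overline{c(s)}$. The central element $z = \sum_s c(s)s$ then acts on $L_\chi$ by a real number $\omega_\chi$.

Given $\chi \in \Irr(W)$ and $t \in \R$, the \emph{height operator} $h$ acts in grade $n$ of any graded $W$-module by
\[
h = z - \omega_\chi + tn.
\]
Thus $L_\psi\la n\ra$ has \emph{height} $\omega_\psi - \omega_\chi + tn$. The operator $h$ commutes with all grade-preserving $W$-maps.

Any operator $F$ on a space $E \otimes \fh$ can be written uniquely as $\sum_{a,b} F_{ba} \otimes e_b\iota_a$. Let $F^{(p)}$ be the operator on $E \otimes \Lambda^p\fh$ given by the same formula. For a graded $W$-module $E$, put
\[
\Theta = t + \textstyle\sum_s c(s)\, s \otimes (s-1) \qquad \text{on $E \otimes \fh$.}
\]
Since $s - 1$ has rank one on $\fh$, the operator $s - 1$ on $\Lambda^p\fh$ is obtained by extending it as a derivation. Therefore
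\begin{equation}\label{eqn:linear}
h|_{E \otimes \Lambda^p\fh} = h|_E \otimes 1 + \Theta^{(p)}.
\end{equation}

\subsection{Verma modules}

We recall some standard facts from~\cite{eg, ggor, br}. The rational Cherednik algebra $\sH_t$ is generated by $\SW$ and commuting elements $y \in \fh^*$, on which $W$ acts in the natural way, subject to $[y_b,x_a] = \Theta_{ba}$. The Verma module $M_t(\chi)$ is $P_\chi$, with $y$ acting by the Dunkl operator
\begin{equation}\label{eqn:dunkl}
y u = t\,\partial_y u + \sum_s c(s) \frac{\la y,\alpha_s\ra}{\alpha_s}(su - s_\chi u).
\end{equation}
Here $\alpha_s \in \fh$ spans the image of $s-1$, and $s_\chi$ denotes the action of $s$ on the factor $L_\chi$ alone. The module $M_t(\chi)$ has a unique graded simple quotient $E_t(\chi)$. It carries a nondegenerate $W$-invariant Hermitian form for which $y_a$ is adjoint to $x_a$ and distinct grades are orthogonal.

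Let $\delta = \sum_a y_a \otimes e_a$, so that $\delta^2 = 0$. Formula~\eqref{eqn:dunkl} gives $\sum_a x_ay_a = h$ on $M_t(\chi)$. By~\eqref{eqn:linear}, for any graded subquotient $N$ of $M_t(\chi)$ we have
\begin{equation}\label{eqn:euler}
d\delta + \delta d = h \qquad\text{on $N \otimes \Lambda^\bullet\fh$.}
\end{equation}
This is the familiar identity underlying Dirac cohomology for $\sH_t$; compare~\cite{ciu}.

Write $\psi \to_t \chi$ if there is a nonzero map of graded $\sH_t$-modules $M_t(\psi)\la n\ra \to M_t(\chi)$ with $n > 0$. In that case $\omega_\psi + tn = \omega_\chi$. Such a map is the same as a nonzero $W$-invariant element $f \in S_n \otimes \Hom(L_\psi,L_\chi)$ with
\begin{equation}\label{eqn:kz}
t\,\partial_y f = \sum_s c(s)\frac{\la y,\alpha_s\ra}{\alpha_s}(s_\chi f - f s_\psi) \qquad\text{for all $y \in \fh^*$.}
\end{equation}
Transposing $f$ shows that
\begin{equation}\label{eqn:transpose}
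\psi \to_t \chi \text{ for the parameter $c$} \iff \bar\chi \to_{-t} \bar\psi \text{ for the parameter $\bar c$.}
\end{equation}

\begin{defn}
A total preorder is \emph{adapted} to $c$ if $\psi \to_t \chi$ implies $\psi \prec \chi$ when $t > 0$, $\psi \sim \chi$ when $t = 0$, and $\psi \succ \chi$ when $t < 0$.
\end{defn}

The \emph{$c$-order}, in which $\psi \precsim \chi$ means $\omega_\psi \le \omega_\chi$, is adapted to $c$. The Calogero--Moser families~\cite{gor, br} are the classes of characters $\chi$ on whose modules $E_0(\chi)$ the center of $\sH_0$ acts in the same way. The function $\omega$ is constant on each family, and $\psi \to_0 \chi$ forces $\psi$ and $\chi$ into one family. So any refinement of the $c$-order that does not split these families is also adapted to $c$.

\section{A vanishing theorem}

Fix a real parameter $c$. For $t \in \R$, let $K^t_\chi$ be the quotient of $P_\chi$ by the submodule generated by all copies of $L_\psi\la n\ra$ with $n > 0$ and height${}\le 0$. Define $\tK^t_\chi$ in the same way, using height${}< 0$.

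\begin{thm}\label{thm:vanish}
Let $\chi \in \Irr(W)$ and $t \in \R$.
\begin{enumerate}
\item Every constituent of $\Tor_\bullet(K^t_\chi)$ has height${}\le 0$.
\item If $L_\psi\la n\ra$ occurs in $\Tor_1(K^t_\chi)$ and has height $0$, then $\psi \to_t \chi$.
\end{enumerate}
\end{thm}
\begin{proof}
Write $K = K^t_\chi$. By construction, $h = 0$ on $K_0$, $h > 0$ on $K_n$ for $n > 0$, and $h \le 0$ on $\Tor_1(K)$.

{\it Step 1. The metric.} We define $W$-invariant positive definite inner products on the $K_n$ inductively, starting with any such product on $K_0$. For $n > 0$ the map $d: K_{n-1} \otimes \fh \to K_n$ is onto. Give $K_n$ the quotient inner product, for which $dd^* = 1$, and then multiply it on each isotypic component by the positive scalar $h$. With this choice,
\begin{equation}\label{eqn:metric}
\textstyle\sum_a x_a x_a^* = h \qquad\text{on $K$.}
\end{equation}
On $K_0$, both sides of~\eqref{eqn:metric} vanish.

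{\it Step 2. The Bochner formula.} On the Koszul complex of $K$ we have $d^* = \sum_a x_a^* \otimes e_a$. The Laplacian $\square = dd^* + d^*d$ is therefore
\[
\square = \textstyle\sum_a x_ax_a^* \otimes 1 + \sum_{a,b} [x_b^*,x_a] \otimes e_b\iota_a.
\]
Let $Q = \square - h$. This operator is self-adjoint, preserves each $K_n \otimes \Lambda^p\fh$, and commutes with $d$ and $d^*$. Let $Q_1$ be its restriction to $K \otimes \fh$. Subtracting~\eqref{eqn:linear} from the formula for $\square$ and using~\eqref{eqn:metric}, we find that
\[
Q = Q_1^{(p)} \qquad\text{on $K \otimes \Lambda^p\fh$.}
\]
In particular $Q = 0$ for $p = 0$. For $p > 0$ and $\eta \in K_n \otimes \Lambda^p\fh$, let $(\iota_a\eta)_I \in K_n$ be the coordinates of $\iota_a\eta$ in an orthonormal basis of $\Lambda^{p-1}\fh$, and put $\xi_I = \sum_a (\iota_a\eta)_I \otimes x_a$. Then $(Q\eta,\eta) = \sum_I (Q_1\xi_I,\xi_I)$. Hence
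\begin{equation}\label{eqn:nakano}
Q \ge 0 \text{ on } K_n \otimes \fh \implies Q \ge 0 \text{ on } K_n \otimes \Lambda^p\fh \text{ for all $p$.}
\end{equation}

{\it Step 3. Positivity.} We show by induction on $n$ that $Q \ge 0$ on $K_n \otimes \fh$. Consider the $Q$-stable Hodge decomposition
\[
K_n \otimes \fh = d^*(K_{n+1}) \oplus d(K_{n-1} \otimes \Lambda^2\fh) \oplus \ker\square .
\]
On the first summand $Q$ vanishes, because it vanishes on $K_{n+1}$. On the second, its eigenvalues are among those on $K_{n-1} \otimes \Lambda^2\fh$, which are nonnegative by induction and~\eqref{eqn:nakano}. The third summand is a graded piece of $\Tor_1(K)$, and there $Q = -h \ge 0$.

Thus $Q \ge 0$ on the entire Koszul complex. On $\ker\square \cong \Tor_\bullet(K)$ this says that $h \le 0$, which proves~(1).

{\it Step 4. The case of equality.} Let $\pi: M_t(\chi) \to K$ be the quotient map. We construct a graded $W$-map $\sigma: K \to M_t(\chi)$ such that
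\[
\pi\sigma = \mathrm{id} \qquad\text{and}\qquad y_a\sigma = \sigma x_a^* \text{ for all $a$.}
\]
Extending $\sigma$ to the Koszul complexes, the second condition reads $\delta\sigma = \sigma d^*$. Let $\sigma$ be the identity in grade~$0$. For $u \in K_n$ with $n > 0$, put $\xi = d^*h^{-1}u \in K_{n-1} \otimes \fh$, and define $\sigma u = d\sigma\xi$. By induction and~\eqref{eqn:metric}, $\pi\sigma u = d\xi = u$. Also $\delta\sigma\xi = \sigma d^*\xi = 0$, so~\eqref{eqn:euler} gives
\[
\delta\sigma u = \delta d\sigma\xi = h\sigma\xi = \sigma d^*u,
\]
as required.

Now let $\xi \in K_{n-1} \otimes \fh$ be harmonic, with $h\xi = 0$. Then $\delta\sigma\xi = 0$, so $\delta(d\sigma\xi) = h\sigma\xi = 0$. That is, $d\sigma\xi \in M_t(\chi)_n$ is killed by $\fh^*$. If $d\sigma\xi = 0$, then $\sigma\xi$ is a boundary, since $\Tor_1(P_\chi) = 0$. In that case $\xi = \pi\sigma\xi$ is a harmonic boundary, and so is zero. Thus $\xi \mapsto d\sigma\xi$ embeds the height-zero part of $\Tor_1(K)$ into the space of vectors killed by $\fh^*$. This proves~(2).
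\end{proof}

\section{Kostka systems from Cherednik algebras}

We now let $t$ vary. The modules $K^t_\chi$ will be seen to grow from $L_\chi$ to $P_\chi$ in finitely many steps.

\begin{lem}\label{lem:filt}
The kernel of $\tK^t_\chi \to K^t_\chi$ has a filtration by modules $K^t_\psi\la n\ra$ with $n > 0$ and $\omega_\psi + tn = \omega_\chi$. For each $\psi$ that appears there is a nonempty chain $\psi \to_t \cdots \to_t \chi$. The filtration is finite if $t \ne 0$.
\end{lem}
\begin{proof}
Call a module $M$ \emph{good} if $h \ge 0$ on $M$, and $h \le 0$ on $\Tor_0(M)$ and $\Tor_1(M)$. The module $\tK^t_\chi$ is good.

Let $M \ne 0$ be good, and choose a surjection $M \to L_\psi\la n\ra$, where $n$ is the lowest grade of $M$. This quotient has height~$0$. So, on $K^t_\psi\la n\ra$, the operator $h$ is the shift of the height operator attached to $\psi$. In particular $h > 0$ on the kernel $J$ of $K^t_\psi\la n\ra \to L_\psi\la n\ra$. The group $\Ext^1(M,J)$ is a subquotient of $\Hom_W(\Tor_1(M),J) = 0$. Our surjection therefore lifts to a map $M \to K^t_\psi\la n\ra$, which is onto. Let $M'$ be its kernel. We have exact sequences
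\[
\Tor_{p+1}(K^t_\psi\la n\ra) \to \Tor_p(M') \to \Tor_p(M).
\]
By Theorem~\ref{thm:vanish}(1), $M'$ is good, and so $\Tor_0(M')$ has height~$0$. By Theorem~\ref{thm:vanish}(2), each of its constituents either occurs in $\Tor_0(M)$ or has type $\mu$ with $\mu \to_t \psi$.

Start with $M = \tK^t_\chi$ and iterate. Each step reduces the dimension of the lowest graded piece, so the resulting filtration is separated. If $t \ne 0$, only finitely many pairs $(\psi,n)$ have height~$0$, so it is finite.
\end{proof}

\begin{lem}\label{lem:walls}
There are real numbers $t_1 < \cdots < t_m$, one of them $0$, such that for all $\chi$,
\[
K^{t_1}_\chi = L_\chi, \qquad \tK^{t_i}_\chi = K^{t_{i+1}}_\chi \quad (1 \le i < m), \qquad \tK^{t_m}_\chi = P_\chi.
\]
\end{lem}
\begin{proof}
Clearly $K^t_\chi = \tK^t_\chi$ equals $L_\chi$ for $t \ll 0$, and $P_\chi$ for $t \gg 0$. By compactness, it is enough to show the following for each $t_0$: both $K^t_\chi$ and $\tK^t_\chi$ equal $K^{t_0}_\chi$ for $t$ slightly below $t_0$, and $\tK^{t_0}_\chi$ for $t$ slightly above $t_0$.

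If $t_0 \ne 0$, this holds because the numbers $(\omega_\chi - \omega_\psi)/n$ accumulate only at~$0$. Let $t_0 = 0$. For small $t < 0$, use the fact that $K^0_\chi$ is finite-dimensional, so that its constituents of positive grade still have positive height. For small $t > 0$, use the fact that the kernel of $P_\chi \to \tK^0_\chi$ is finitely generated, so that its generators still have negative height.
\end{proof}

\begin{thm}\label{thm:kostka}
Let $W$ be any complex reflection group. Every preorder adapted to a real parameter $c$ is a Kostka preorder. Moreover, $\bnabla_\chi = K^0_\chi$ and $\nabla_\chi = \tK^0_\chi$.
\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:filt} at each of the $t_i$ in Lemma~\ref{lem:walls}.
\begin{itemize}
\item The values $t_i < 0$ show that all types of $K^0_\chi$ in positive grades are $\succ \chi$.
\item The value $0$ shows that the kernel of $\tK^0_\chi \to K^0_\chi$ is filtered by $K^0_\psi\la n\ra$ with $\psi \sim \chi$ and $n > 0$.
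\item The values $t_i > 0$ show that the kernel of $P_\chi \to \tK^0_\chi$ has a finite filtration by $\tK^0_\psi\la n\ra$ with $\psi \prec \chi$.
\end{itemize}
Hence all types of $\tK^0_\chi$ are $\succsim \chi$, while the kernel of $P_\chi \to \tK^0_\chi$ is generated by types $\prec \chi$. So $\tK^0_\chi = \nabla_\chi$. The first two statements then give $K^0_\chi = \bnabla_\chi$, and we conclude that the preorder is stratifying. By~\eqref{eqn:transpose}, the conjugate preorder is adapted to $\bar c$, so it is stratifying too.
\end{proof}

\begin{cor}\label{cor:green}
For a preorder adapted to a real parameter, the modules $\bnabla_\chi$, together with those for the conjugate preorder, form a Kostka system. The Kostka functions produced by the Lusztig--Shoji algorithm, normalized as in~\cite[Theorem~2.10]{kat:hsgp}, are polynomials with nonnegative integer coefficients.
\end{cor}
\begin{proof}
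By Lemma~\ref{lem:basic}(3), $\uHom^\bullet(\bnabla_\chi,\bnabla_\psi) = 0$ for $\chi \prec \psi$, and likewise for the conjugate preorder. Kato shows that these vanishing statements imply that the modules form a Kostka system, and that their graded multiplicities are then the output of the algorithm~\cite[Proposition~2.16 and Theorem~2.17]{kat:hsgp}.
\end{proof}

\section{Families for Coxeter groups}

In this section $W$ is a finite Coxeter group, $\fh$ is the sum of its geometric representation and a trivial representation (possibly zero), and $c = 1$. Let $\varepsilon$ be the sign character, so that $\omega_{\chi\varepsilon} = -\omega_\chi$.

\subsection{The Kazhdan--Lusztig order}

Let $\le$ be the preorder on $\Irr(W)$ induced by the order on two-sided cells, normalized so that $\varepsilon$ is minimal. Its equivalence classes are Lusztig's families. We use the following standard facts; see~\cite{lus, geck}, and~\cite{ew} for the positivity on which they rest.
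\begin{enumerate}
\item[(KL1)] We have $\psi \le \chi$ if and only if $\chi\varepsilon \le \psi\varepsilon$.
\item[(KL2)] If $\psi \le \chi$, then $a_\psi \ge a_\chi$ and $\omega_\psi \le \omega_\chi$. In each case, equality holds exactly when $\psi$ and $\chi$ lie in the same family.
\item[(KL3)] Let $W'$ be a parabolic subgroup, and let $\psi' \in \Irr(W')$. There is a type $\psi_0$ of $\Ind_{W'}^W \psi'$ such that $\psi_0 \le \chi$ whenever $\chi|_{W'}$ has a type $\chi' \ge \psi'$.
\end{enumerate}
The assertion about $\omega$ in (KL2) comes from the formula $\omega_\chi = a_{\chi\varepsilon} - a_\chi$. Statement (KL3) is the twist by $\varepsilon$ of the usual compatibility of cells with induction. Namely, if $\mu' \in \Irr(W')$ belongs to the cell of $w \in W'$, then all types of $\Ind_{W'}^W\mu'$ belong to cells $\le_{LR} w$, and those in the truncated induction, which is nonzero, belong to the cell of~$w$.

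\begin{thm}\label{thm:kl}
If $t \ge 0$ and $\psi \to_t \chi$, then $\psi \le \chi$.
\end{thm}

For $G(m,1,n)$, compatibility of category $\mathcal{O}$ with the $a$-function was proved combinatorially in~\cite{cgg}. We will prove Theorem~\ref{thm:kl} by induction on $|W|$, after three lemmas. Fix $t \ge 0$.

\begin{lem}\label{lem:factors}
Assume that Theorem~\ref{thm:kl} holds for $W$. Then every composition factor $E_t(\psi)\la m\ra$ of $M_t(\chi)$ has $\psi \le \chi$. For any graded $\sH_t$-subquotient $N$ of $M_t(\chi)$, all types of $\Tor_\bullet(N)$ are $\le \chi$.
\end{lem}
\begin{proof}
Each such $N$ has a filtration by modules $E_t(\mu)\la j\ra$, and $\Tor_0(E_t(\mu)) = L_\mu$. Let $\rad M_t(\mu)$ be the kernel of $M_t(\mu) \to E_t(\mu)$. For $p > 0$ we have
\begin{equation}\label{eqn:rad}
\Tor_p(E_t(\mu)) \cong \Tor_{p-1}(\rad M_t(\mu)).
\end{equation}
So the second assertion follows from the first by induction on $p$.

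Suppose that the first assertion fails, and choose a counterexample $(\chi,\psi,m)$ with $m$ minimal. Then $m > 0$. Write $E_t(\psi)\la m\ra = N_1/N_2$ with $N_2 \subset N_1 \subset M_t(\chi)$. Let $H^i(N,\delta)$ denote the cohomology of $(N \otimes \Lambda^\bullet\fh,\delta)$. The obstruction to lifting $L_\psi\la m\ra \subset H^0(N_1/N_2,\delta)$ to $H^0(N_1,\delta)$ lies in $H^1(N_2,\delta)$.

Only the factors $E_t(\mu)\la j\ra$ of $N_2$ with $0 < j < m$ contribute to that group in grade $m$. They have $\mu \le \chi$, by minimality. The Hermitian form on $E_t(\mu)$ shows that $H^1(E_t(\mu),\delta) \cong \Tor_1(E_t(\mu))$ as graded $W$-modules. By~\eqref{eqn:rad}, if $L_\nu\la m-j\ra$ occurs in the latter, then $E_t(\nu)\la m-j\ra$ is a composition factor of $M_t(\mu)$. Minimality gives $\nu \le \mu \le \chi$, so $\nu \ne \psi$. The obstruction therefore vanishes. Hence $\psi \to_t \chi$, and $\psi \le \chi$, a contradiction.
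\end{proof}

\subsection{Localization}

For $v \in \fh^*$, let $\fm \subset S$ be its maximal ideal, and let $W_v$ be its stabilizer, a parabolic subgroup. The group $W_v$ acts on $\Tor_p(N;v) = \Tor^S_p(S/\fm,N)$. The next lemma is a variant of the restriction and degeneration constructions of~\cite{be, ggjl}.

\begin{lem}\label{lem:local}
Assume that Theorem~\ref{thm:kl} holds for $W_v$, and let $N \subset M_t(\chi)$ be a graded $\sH_t$-submodule. For each type $\psi'$ of $\Tor_\bullet(N;v)$, there is a type $\chi'$ of $\chi|_{W_v}$ with $\psi' \le \chi'$.
\end{lem}
\begin{proof}
A reflection $s$ lies in $W_v$ if and only if $\alpha_s \in \fm$. For $y \in \fh^*$, define an operator on $S_\fm \otimes L_\chi$ by
\[
y'u = t\,\partial_y u + \sum_{s \in W_v} \frac{\la y,\alpha_s\ra}{\alpha_s}(su - s_\chi u) - \sum_{s \notin W_v} \frac{\la y,\alpha_s\ra}{\alpha_s}\, s_\chi u,
\]
where the sums run over reflections. For $u \in N$ we have
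\[
y'u = yu - \sum_{s \notin W_v} \frac{\la y,\alpha_s\ra}{\alpha_s}\, su \in N_\fm.
\]
Elements of $N_\fm$ can be written with $W_v$-invariant denominators, so the Leibniz rule shows that $y'$ preserves $N_\fm$.

Give $S_\fm \otimes L_\chi$ the $\fm$-adic filtration, and $N_\fm$ the induced filtration. The operator $y'$ lowers the filtration by at most one step, and its last sum preserves the filtration. So $y'$ induces the Dunkl operator for $W_v$ on $\gr(S_\fm \otimes L_\chi) \cong S \otimes L_\chi$. Thus $\gr N_\fm$ is a graded submodule, for the Cherednik algebra of $(W_v,\fh)$, of a direct sum of Verma modules $M_t(\chi')$ with $\chi'$ a type of $\chi|_{W_v}$. By Lemma~\ref{lem:factors}, each type of $\Tor_\bullet(\gr N_\fm)$ is $\le$ one of these $\chi'$.

By the Artin--Rees lemma, the spectral sequence of the filtered Koszul complex converges. So every type of $\Tor_\bullet(N;v)$ occurs in $\Tor_\bullet(\gr N_\fm)$.
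\end{proof}

For $X \in \Db(\SW)$, let $[X] = \sum_p (-1)^p \Tor_p(X)$, regarded as a virtual character of $W$. Computing with a complex of projectives, we see that
\begin{equation}\label{eqn:restrict}
[X]|_{W_v} = \textstyle\sum_p (-1)^p \Tor_p(X;v).
\end{equation}

\begin{lem}\label{lem:elliptic}
Assume that $\fh \ne 0$, and let $k \le 0$. Let $M$ be a module such that all types $\mu$ of $\Tor_\bullet(M)$ have $\omega_\mu \le k$. Let $\theta$ be the part of $[M]$ involving the characters with $\omega_\mu = k$, and assume that $\theta(1) \ne 0$. Then there are a point $v \ne 0$ and a type $\psi'$ of $\Tor_\bullet(M;v)$ such that all types $\mu$ of $\Ind_{W_v}^W\psi'$ have $\omega_\mu \ge k$.
\end{lem}
\begin{proof}
We apply Theorem~\ref{thm:kostka} to the $c$-order. Let $\mathcal{A}$ be the triangulated category generated by the $P_\mu\la n\ra$ with $\omega_\mu < k$, and $\mathcal{B}$ the one generated by the $\nabla_\mu\la n\ra$ with $\omega_\mu = k$. The cohomology of an object of $\mathcal{B}$ has only types with $\omega \ge k$, so $\Hom(\mathcal{A},\mathcal{B}) = 0$. By Lemma~\ref{lem:basic}(1), $M$ lies in the triangulated category generated by $\mathcal{A}$ and $\mathcal{B}$. Hence (see~\cite[\S 1]{bk}) there is a distinguished triangle
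\[
M' \to M \to \bar M \to \qquad\text{with $M' \in \mathcal{A}$ and $\bar M \in \mathcal{B}$.}
\]
In particular $[\bar M] = \theta + \theta'$, where $\theta'$ involves only characters with $\omega < k$.

We claim that $\bar M$ is not supported at the origin. Suppose that it is. By~\eqref{eqn:restrict}, $[\bar M]$ vanishes on every $w \in W$ having $1$ as an eigenvalue. Every other $w$ has $\varepsilon(w) = (-1)^{\dim\fh}$. Hence $[\bar M]\varepsilon = \pm[\bar M]$, and all characters in $[\bar M]$ satisfy $\omega \ge -k \ge k$. It follows that $\theta' = 0$ and $\theta(1) = [\bar M](1) = 0$, contrary to our assumption.

Choose $v \ne 0$ in the support of $\bar M$, and let $H$ be the highest cohomology module of $\bar M$ with $H_\fm \ne 0$. Then $H/\fm H$ is a nonzero summand of $\Tor_\bullet(\bar M;v)$. Let $\psi'$ be one of its types. By the Chinese remainder theorem, $\Ind_{W_v}^W(H/\fm H)$ is a quotient of $H$. So all types of $\Ind_{W_v}^W\psi'$ have $\omega \ge k$. By Frobenius reciprocity, $\psi'$ does not occur in $\mu|_{W_v}$ when $\omega_\mu < k$. Thus it does not occur in $\Tor_\bullet(M';v)$, and it must occur in $\Tor_\bullet(M;v)$.
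\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kl}]
There is nothing to prove for the trivial group. Let $W \ne 1$, and assume the theorem for its proper parabolic subgroups. We may assume that $\fh^W = 0$. Indeed, if we expand a solution of~\eqref{eqn:kz} as a polynomial in a basis of $\fh^W$, each coefficient is a solution for the geometric representation. (A nonzero solution of grade~$0$ forces $\psi = \chi$.)

Twisting both $\psi$ and $\chi$ by $\varepsilon$ changes the sign of the right side of~\eqref{eqn:kz}. Together with~\eqref{eqn:transpose}, this shows that $\psi \to_t \chi$ is equivalent to $\chi\varepsilon \to_t \psi\varepsilon$. We have $\omega_\psi \le \omega_\chi$, so at least one of $\omega_\psi$ and $\omega_{\chi\varepsilon}$ is${}\le 0$. By (KL1), we may assume that $k = \omega_\psi \le 0$.

Let $M$ be the image of a nonzero map $M_t(\psi) \to M_t(\chi)\la -n\ra$. Apply~\eqref{eqn:euler} to $M$, viewed as a quotient of $M_t(\psi)$. It shows that every constituent $L_\mu\la j\ra$ of $\Tor_\bullet(M)$ has $\omega_\mu = k - tj \le k$. In the notation of Lemma~\ref{lem:elliptic}, if $t > 0$, then $\theta = \psi$. If $t = 0$, then $\theta = [M]$, and $\theta(1)$ is the rank of the nonzero torsion-free $S$-module $M$. In both cases $\theta(1) > 0$. Let $v$ and $\psi'$ be given by that lemma, and let $\psi_0$ be as in (KL3). Then $W_v \ne W$, and $\omega_{\psi_0} \ge k$.

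Lemma~\ref{lem:local}, applied to the inclusion of $M\la n\ra$ in $M_t(\chi)$, shows that $\psi'$ is $\le$ some type of $\chi|_{W_v}$. So $\psi_0 \le \chi$.

Next, let $N$ be the kernel of $M_t(\psi) \to M$. The type $\psi'$ occurs in $\Tor_\bullet(M_t(\psi);v)$ or in $\Tor_\bullet(N;v)$. Applying Lemma~\ref{lem:local} to these two modules gives $\psi_0 \le \psi$. Since $\omega_{\psi_0} \ge \omega_\psi$, (KL2) shows that $\psi_0$ and $\psi$ lie in the same family. Therefore $\psi \le \chi$.
\end{proof}

\subsection{Consequences}

A total preorder is \emph{compatible with cells} if $\psi \le \chi$ implies $\psi \precsim \chi$, with $\psi \prec \chi$ when $\psi$ and $\chi$ lie in different families. By (KL2), one example is the preorder by decreasing $a$-value. Another is obtained from it by breaking ties between families arbitrarily.

\begin{cor}\label{cor:cells}
Every preorder compatible with cells is adapted to $c = 1$, and hence is a Kostka preorder.
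\end{cor}
\begin{proof}
Let $\psi \to_t \chi$, so that $\chi \to_{-t} \psi$ by~\eqref{eqn:transpose}. If $t = 0$, Theorem~\ref{thm:kl} gives $\psi \le \chi \le \psi$. If $t > 0$, it gives $\psi \le \chi$, and the families differ because $\omega_\psi < \omega_\chi$. The case $t < 0$ is symmetric.
\end{proof}

\begin{cor}\label{cor:cm}
For a finite Coxeter group with equal nonzero parameters, each Calogero--Moser family is contained in a single Lusztig family.
\end{cor}
\begin{proof}
By rescaling we may take $c = 1$. The Calogero--Moser families are the blocks of the restricted Cherednik algebra. Since its projective modules are filtered by baby Verma modules, the blocks are generated by linking $\chi$ to the composition factors of its baby Verma module~\cite{gor}. That module is a quotient of $M_0(\chi)$. Each of its factors $E_0(\psi)\la m\ra$ has $\omega_\psi = \omega_\chi$, and has $\psi \le \chi$ by Lemma~\ref{lem:factors}. Now use (KL2).
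\end{proof}

\section{Main results}

Let $W$ again be any complex reflection group, and let $\precsim$ be a Kostka preorder.

\subsection{Construction of the exotic $t$-structure}

We obtain the $t$-structure from a tilting object, rather than by the method of~\cite{ach}. The construction is Ringel's~\cite{rin}; it was extended by Fujita~\cite{fuj} to affine quasi-hereditary algebras that are finite over their centers.

Let $\nabla'_\chi$ denote the modules attached to the conjugate preorder, and put $\Delta_\chi = \D\nabla'_{\bar\chi}$. By Lemma~\ref{lem:basic}(1), $\Delta_\chi$ is a bounded complex with $P_\chi$ in degree~$0$, and sums of $P_\mu\la n\ra$ with $\mu \prec \chi$ in positive degrees.

\begin{lem}\label{lem:orth}
For $i \ne 0$ we have $\uHom^i(\Delta_\chi,\nabla_\psi) = \uHom^i(\Delta_\chi,\bnabla_\psi) = 0$. The space $\uHom(\Delta_\chi,\bnabla_\psi)$ is $\C$, in grade~$0$, if $\chi = \psi$, and is zero otherwise.
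\end{lem}
\begin{proof}
Let $M$ be $\nabla_\psi$ or $\bnabla_\psi$. If $\psi \succsim \chi$, then $M$ has no types $\prec \chi$. So $\uHom^\bullet(\Delta_\chi,M) = \uHom(P_\chi,M)$, and the claims follow. If $\psi \prec \chi$, then by Lemma~\ref{lem:basic}, $M$ has a finite resolution by sums of $P_\mu\la n\ra$ with $\mu \prec \chi$. For such $\mu$ we have $\uHom^\bullet(\Delta_\chi,P_\mu) \cong \uHom^\bullet(P_{\bar\mu},\nabla'_{\bar\chi}) = 0$.
\end{proof}

\begin{lem}\label{lem:tilt}
For each $\chi$ there is an object $T_\chi \in \Db(\SW)$ with the following properties.
\begin{enumerate}
\item There is a distinguished triangle $Y \to T_\chi \to \Delta_\chi \to$, where $Y$ is an iterated extension of objects $\Delta_\psi\la n\ra$ with $\psi \succ \chi$.
\item For all $\psi$ and all $i \ne 0$, we have $\uHom^i(T_\chi,\Delta_\psi) = \uHom^i(T_\chi,P_\psi) = 0$.
\end{enumerate}
\end{lem}
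\begin{proof}
In this proof, phyla are those of the conjugate preorder. Start with $U = \nabla'_{\bar\chi}$. By Lemma~\ref{lem:basic}(2), $\uHom^1(\nabla'_\psi,U) = 0$ for $\psi$ in the phylum of $\bar\chi$ or below it. We treat the higher phyla $\phy$ in increasing order.

For $\psi \in \phy$, the $S^W$-module $\uHom^1(\nabla'_\psi,U)$ is finitely generated. Homogeneous generators of these modules determine an extension
\[
0 \to U \to U^+ \to F \to 0,
\]
where $F$ is a finite sum of $\nabla'_\psi\la n\ra$ with $\psi \in \phy$. The connecting maps $\uHom(\nabla'_\psi,F) \to \uHom^1(\nabla'_\psi,U)$ are onto for $\psi \in \phy$. Lemma~\ref{lem:basic}(2), applied to $F$, shows that $\uHom^1(\nabla'_\psi,U^+) = 0$ for $\psi$ in $\phy$ or below it. Replace $U$ by $U^+$ and continue.

In the end, $\uHom^1(\nabla'_\psi,U) = 0$ for all $\psi$. Dimension shifting with Definition~\ref{defn:kostka}(2) gives $\uHom^i(\nabla'_\psi,U) = 0$ for all $i > 0$. Take $T_\chi = \D U$.
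\end{proof}

Let $T = \bigoplus_\chi T_\chi$ and $R = \uHom(T,T)^{\mathrm{op}}$. The graded algebra $R$ is finitely generated as a module over $S^W$, which acts centrally.

\begin{prop}\label{prop:ringel}
There is an equivalence $\Phi: \Db(\SW) \simto \Db(R\lgmod)$ with $H^i(\Phi X) \cong \uHom^i(T,X)$. It identifies $\Dfd(\SW)$ with the category of objects having finite-dimensional cohomology.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:tilt}, $\uHom^i(T,T) = 0$ for $i \ne 0$. Descending induction on phyla shows that the thick subcategory generated by the $T\la n\ra$ contains every $\Delta_\chi$. Ascending induction then shows that it contains every $P_\chi$. By derived Morita theory~\cite{ric, kel}, $\Phi = R\uHom(T,-)$ is an equivalence between the unbounded derived categories of all graded modules over $\SW$ and over $R$, and it preserves perfect complexes in both directions.

The objects $T$ and $\SW$, with their grade shifts, generate the same thick subcategory. So $\bigoplus_i \uHom^i(T,X)$ is finitely generated over $S^W$ if and only if $\bigoplus_i H^i(X)$ is. The same holds for finite-dimensionality. This gives both assertions.
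\end{proof}

\begin{thm}\label{thm:tstruc}
The categories
\begin{align*}
D^{\le 0} &= \{ X \mid \uHom^i(X,\bnabla_\chi) = 0 \text{ for all $\chi$ and all $i < 0$} \}, \\
D^{\ge 0} &= \{ X \mid \uHom^i(\Delta_\chi,X) = 0 \text{ for all $\chi$ and all $i < 0$} \}
\end{align*}
form a bounded $t$-structure on $\Db(\SW)$, with heart $\Ex^+ \cong R\lgmod$. It restricts to a $t$-structure on $\Dfd(\SW)$, with heart $\Ex \cong R\lgmodfd$.

Each $\bnabla_\chi$ lies in the finite-length category $\Ex$, and has a simple socle $\Sigma_\chi$. The $\Sigma_\chi\la n\ra$ are pairwise nonisomorphic and exhaust the simple objects. All composition factors of $\bnabla_\chi/\Sigma_\chi$ are of the form $\Sigma_\psi\la n\ra$ with $\psi \prec \chi$.
\end{thm}
\begin{proof}
Pull back the standard $t$-structure along $\Phi$, and call its heart $\Ex^+$. It restricts to $\Dfd(\SW)$ by Proposition~\ref{prop:ringel}. By Lemmas~\ref{lem:orth} and~\ref{lem:tilt}, the objects $\bnabla_\chi$, $\nabla_\chi$, $\Delta_\chi$ and $P_\chi$ all lie in $\Ex^+$. Since $T$ is an iterated extension of objects $\Delta_\chi\la n\ra$ of the heart, the nonnegative part of the $t$-structure is $D^{\ge 0}$.

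For the same reason, every nonzero object of $\Ex^+$ receives a nonzero map from some $\Delta_\psi\la n\ra$. Let $\Sigma_\chi$ be the image of a nonzero map $\Delta_\chi \to \bnabla_\chi$. By Lemma~\ref{lem:orth}, every nonzero subobject of $\bnabla_\chi$ contains $\Sigma_\chi$. So $\Sigma_\chi$ is the simple socle. The same lemma shows that the $\Sigma_\chi\la n\ra$ are pairwise nonisomorphic.

The Grothendieck group of perfect complexes of graded $R$-modules is free over $\Z[q,q^{-1}]$, with a basis given by the indecomposable graded projectives up to shift. By Proposition~\ref{prop:ringel} and its proof, this group has rank $|\Irr(W)|$. So there are no other simple objects.

The functor $\uHom(T_\psi,-)$ is exact on $\Ex^+$, and is nonzero on $\Sigma_\psi$. For $\psi \succsim \chi$, its value on $\bnabla_\chi$ is one-dimensional if $\psi = \chi$, and zero otherwise. This gives the assertion about $\bnabla_\chi/\Sigma_\chi$.

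Finally, the nonpositive part of the $t$-structure is contained in $D^{\le 0}$, because the $\bnabla_\chi$ lie in the heart. Conversely, suppose that the top cohomology object of $X$ lies in degree $m > 0$. That object has a simple quotient $\Sigma_\chi\la n\ra \subset \bnabla_\chi\la n\ra$. So there is a nonzero map $X \to \bnabla_\chi\la n\ra[-m]$, and $X \notin D^{\le 0}$.
\end{proof}

The formula for $D^{\le 0}$ is the one in~\cite[Theorem~6.3]{ach}. So in the setting of that paper, the $t$-structure on $\Dfd(\SW)$ is Achar's exotic $t$-structure.

\subsection{Derived equivalence}

\begin{thm}\label{thm:dereq}
Let $W$ be a complex reflection group, and let $\precsim$ be a Kostka preorder on $\Irr(W)$. This includes the following cases:
\begin{enumerate}
\item $W$ is arbitrary, and $\precsim$ is the $c$-order for a real parameter $c$, or any other preorder adapted to $c$;
\item $W$ is a finite Coxeter group, and $\precsim$ is compatible with cells;
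\item $\precsim$ comes from a generalized Springer correspondence.
\end{enumerate}
Then there are equivalences of triangulated categories
\[
\Db\Ex \simto \Dfd(\SW) \qquad\text{and}\qquad \Db\Ex^+ \simto \Db(\SW).
\]
\end{thm}
\begin{proof}
The three cases are Kostka preorders by Theorem~\ref{thm:kostka}, Corollary~\ref{cor:cells} and Kato's theorem, respectively. The second equivalence is Proposition~\ref{prop:ringel}.

For the first, we must show that $\Db(R\lgmodfd)$ is equivalent to the subcategory of $\Db(R\lgmod)$ of objects with finite-dimensional cohomology. By~\cite[Theorem~13.2.8]{ks}, it suffices to check that a finite-dimensional submodule of any $M \in R\lgmod$ maps injectively to some finite-dimensional quotient of $M$. Let $I \subset S^W$ be the ideal of invariants of positive grade. Then $M/I^jM$ is such a quotient for $j \gg 0$.
\end{proof}

\subsection{Tilting}

In~\cite[\S 6.3]{ach} it is suggested that the $P_\chi$ should be ``protilting'' objects for $\Ex$, and that~\eqref{eqn:main} should be a form of Ringel duality. In $\Ex^+$ no limits are needed.

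\begin{prop}
Each $P_\chi$ lies in $\Ex^+$. There it has a finite filtration by objects $\nabla_\psi\la n\ra$, and also a finite filtration by objects $\Delta_\psi\la n\ra$. Moreover, $\Ext^i_{\Ex^+}(\Delta_\chi,\nabla_\psi\la n\ra) = 0$ for $i > 0$.
\end{prop}
\begin{proof}
We have seen that all these objects lie in $\Ex^+$. A distinguished triangle with terms in the heart is a short exact sequence. So the first filtration comes from Definition~\ref{defn:kostka}(2), and the second by applying $\D$ to the same condition for the conjugate preorder. The vanishing follows from Lemma~\ref{lem:orth} and Theorem~\ref{thm:dereq}.
\end{proof}

\begin{rmk}
It is also asserted in~\cite[Theorem~6.3]{ach} that certain objects $\bDelta_\chi$ lie in $\Ex$. We have not used this, and it can fail.

Take the Springer correspondence in type $F_4$. Let $\chi$ and $\psi$ correspond to the trivial local systems on the classes $F_4(a_3)$ and $B_3$, and place the phylum of $\psi$ immediately above that of $\chi$. The first class is distinguished and lies in the closure of the second. So $\nabla_\chi = \bnabla_\chi$ is finite-dimensional and contains $\psi$. Hence $\uHom(\Delta_\chi,\Delta_\psi) \cong \uHom(\nabla_\psi,\nabla_\chi)$ is nonzero and finite-dimensional.

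The reductive centralizer for $B_3$ is connected of rank one. So $\uHom(\Delta_\psi,\Delta_\psi)$ is a polynomial ring $\C[u]$, and $\bDelta_\psi$ is the cone of $u$. Since $u$ acts nilpotently on $\uHom(\Delta_\chi,\Delta_\psi)$, it is not a monomorphism in $\Ex^+$. Its cone is therefore not in the heart. The equivalence~\eqref{eqn:main} holds nonetheless, by Theorem~\ref{thm:dereq}.
\end{rmk}

\end{document}
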